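\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{citedtheorem}{Theorem}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\A{\mathbb{A}}
\def\PP{\mathbb{P}}
\def\cC{\mathcal{C}}
\def\cX{\mathcal{X}}
\def\cO{\mathcal{O}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sec}{Sec}

\title[Polynomial growth of curves and sections]{Polynomial growth of curves and sections on varieties with a large pro-$\ell$ fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a projective variety having a finite étale cover with large pro-$\ell$ fundamental group, the curves of given genus and of degree at most $h$ form at most $h^{O(1)}$ irreducible families, in every characteristic other than $\ell$. For smooth projective varieties of this kind, the same bound holds for the families of rational points of height at most $h$ over a complex function field, and for the number of such points over a global function field.
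\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main theorems}
Let $\ell$ be a prime that is invertible in the base field. A \emph{pro-$\ell$ torsor} is a compatible system of étale torsors under the finite quotients of a pro-$\ell$ group. On a variety over an algebraically closed field, such a torsor is \emph{large} if its pullback by every non-constant morphism from a smooth connected curve has infinite monodromy. A variety $X$ is \emph{$\ell$-large} if there is a large pro-$\ell$ torsor on some surjective finite étale cover of $X$.

Varieties that are finite over an abelian variety are $\ell$-large, and so are those carrying a large $\ell$-adic local system. A complex variety whose fundamental group has a large linear representation, over any field, is $\ell$-large for some $\ell$, because a finitely generated linear group is virtually residually a finite $\ell$-group for some $\ell$.

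\begin{theorem}\label{thm:curves}
Let $X$ be an $\ell$-large projective variety over an algebraically closed field, endowed with an ample line bundle, and let $g\geq 0$. There is a constant $\kappa$ such that, for every $h\geq 2$, the moduli space of non-constant morphisms of degree at most $h$ from smooth projective curves of genus $g$ to $X$ has at most $h^{\kappa}$ irreducible components.
\end{theorem}

Now let $B$ be a smooth, projective, geometrically connected curve over a field $k$, and let $X$ be a smooth, projective, geometrically connected variety over $K=k(B)$. Choose a model $\overline{\cX}\to B$ of $X$, with $\overline{\cX}$ closed in a projective space over $k$. The \emph{height} of a point of $X(K)$ is the degree of the corresponding section.

\begin{theorem}\label{thm:points}
Assume that $X_{\overline K}$ is $\ell$-large. There is a constant $\kappa$ such that the following holds for every $h\geq 2$.
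\begin{enumerate}
\item If $k$ is algebraically closed of characteristic $0$, the scheme of sections of $\overline{\cX}\to B$ of degree at most $h$ has at most $h^{\kappa}$ irreducible components.
\item If $k$ is finite, at most $h^{\kappa}$ points of $X(K)$ have height at most $h$.
\end{enumerate}
\end{theorem}

Corollary \ref{cor:integral} gives a version of (2) for integral points. Polynomial growth does occur. The étale covers of degree at most $h$ of a complex elliptic curve form about $h^2$ families, and an abelian variety of rank $\rho$ over a global function field has about $h^{\rho/2}$ points of height at most $h$.

\subsection{Some context}
Ellenberg, Lawrence and Venkatesh \cite{ELV} proved that a variety over a number field with a quasi-finite geometric period map has $O_\varepsilon(H^\varepsilon)$ integral points of multiplicative height at most $H$. Brunebarbe and Maculan \cite{BM} obtained this bound for varieties with a large étale fundamental group. In terms of $h=\log H$, these estimates are subexponential. The example of abelian varieties leads one to ask whether the true growth is polynomial in $h$. Chiu \cite{Chiu} recently constructed coverings of polylogarithmic size of the points of bounded height, under several conditions on a tower of étale covers, which he verified for abelian varieties.

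Theorem \ref{thm:points} answers the question over function fields, for $\ell$-large varieties. No rate of growth is assumed for the monodromy of subvarieties. We do not treat number fields, nor large fundamental groups without a pro-$\ell$ hypothesis.

Over the complex numbers, the objects to be counted are families, and Bézout's theorem bounds their number only exponentially. The determinant method used in \cite{ELV,BM} sorts the points into residue classes, so it needs finite residue fields. We work instead with \emph{pairs} of points on the same curve. If $\cX$ denotes the total space, the pairs lift to a few étale covers of $\cX\times\cX$, on which there is a function of small degree vanishing to high order along a lift of the diagonal. This produces one algebraic relation that is satisfied by any two points of any of our curves. The argument also allows the source curve to move in moduli, which is needed for Theorem \ref{thm:curves}.

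\subsection{Related results}
For complex varieties with a big semisimple local system, hyperbolicity theorems are known outside a proper closed subset; see the survey \cite{Deng}. They rest on non-abelian Hodge theory. Our hypothesis includes abelian varieties, non-linear pro-$\ell$ groups and positive characteristic.

Several ingredients of the proof have a history. Passing to twists of étale covers and arguing by induction on subvarieties is the strategy of \cite{ELV,BM}. Chenal \cite[Section 3]{Chenal} constructs infinite towers from the fact that a Galois action which is trivial on a Frattini quotient factors through a pro-$\ell$ group with few generators. We use the same device in Lemmas \ref{lem:group} and \ref{lem:fibration}, to bound the number of twists. The growth of Seshadri constants in étale towers was studied by Di Cerbo and Di Cerbo \cite{DD}. The use of the diagonal recalls Mumford's gap principle \cite{Mumford}, and differentiating an auxiliary section to gain multiplicity is the method of Ein, Küchle and Lazarsfeld \cite{EKL}. Lemma \ref{lem:derivative} is an Eisenstein theorem in the spirit of Dwork and Robba \cite{DR}.

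\subsection{Organization of the article}
Section 2 collects facts about degrees and pro-$\ell$ groups. Section 3 constructs the auxiliary hypersurface. Section 4 is the heart of the proof: it places all the sections of degree at most $h$ in families of curves of polynomial degree. We count points over finite fields in Section 5, and irreducible components in Section 6.

\subsection{AI disclosure}
This article was produced by an AI system and has not been refereed.

\section{A brief review of degrees and pro-$\ell$ groups}

In Sections 2, 3 and 4, the field $k$ is algebraically closed, of characteristic $p\geq 0$ with $p\neq\ell$.

\subsection{Degrees and multiplicities}
The degree of a closed subset of an affine space is the sum of the degrees of its irreducible components. It is multiplicative in products, submultiplicative in intersections, and it does not increase when one takes the closure of the image under a linear map \cite{Heintz}.

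We also need the following comparison of symbolic and ordinary powers \cite{ELS,HH}.

\begin{citedtheorem}[Ein--Lazarsfeld--Smith, Hochster--Huneke]
Let $I$ be a radical ideal of a polynomial ring over a field, whose associated primes have height at most $r$. Then $I^{(rj)}\subset I^j$ for all $j\geq1$.
\end{citedtheorem}

Over the complex numbers, the next lemma goes back to Waldschmidt and Skoda.

\begin{lemma}\label{lem:skoda}
Suppose that a non-zero polynomial of degree at most $j\delta$ has multiplicity at least $rj$ at every point of a set $S\subset\A^r(k)$. Then $S$ lies in a hypersurface of degree at most $\delta$.
\end{lemma}

\begin{proof}
The polynomials of degree at most $\delta$ form a finite-dimensional space, so we may assume that $S$ is finite. Let $I$ be its homogeneous ideal in $\PP^r$. The homogenized polynomial lies in $I^{(rj)}\subset I^j$. Hence $I$ contains a non-zero form of degree at most $\delta$.
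\end{proof}

\subsection{Pro-$\ell$ groups}
The first lemma will give covers of any prescribed degree $\mu=\ell^j$, in number polynomial in $\mu$.

\begin{lemma}\label{lem:group}
Let $\Gamma\subset N$ be closed normal subgroups of a pro-$\ell$ group $E$. Assume that $\Gamma$ is infinite and that $N/\Gamma$ is topologically generated by $d$ elements. For every power $\mu$ of $\ell$, there is a set $\mathcal H$ of at most $\mu^d$ open subgroups of index $\mu$ in $N$, stable under conjugation by $E$, such that every closed complement of $\Gamma$ in $N$ lies in a member of $\mathcal H$.
\end{lemma}

\begin{proof}
Choose a finite quotient of $E$ in which the image of $\Gamma$ has order at least $\mu$. The chief factors of a finite $\ell$-group have order $\ell$. So $\Gamma$ has an open subgroup $\Gamma'$ of index $\mu$ which is normal in $E$. Let $\mathcal H$ be the set of inverse images in $N$ of the closed complements of $\Gamma/\Gamma'$ in $N/\Gamma'$. Such a complement is determined by its elements above $d$ generators of $N/\Gamma$, and there are $\mu$ possibilities for each of them.
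\end{proof}

\begin{lemma}\label{lem:fibration}
Let $M$ be a smooth connected variety. Let $\mathcal V\to M$ be the complement of a smooth relative divisor, possibly empty, in a smooth projective $M$-scheme with connected fibers. Let $\Pi$ be the pro-$\ell$ fundamental group of a geometric fiber. Assume that $\mathcal V\to M$ has a section and that $\pi_1(M)$ acts trivially on the Frattini quotient of $\Pi$.

Then $\Pi$ is a closed normal subgroup of a pro-$\ell$ group $A$, and $\mathcal V$ carries an $A$-torsor with two properties. The induced $A/\Pi$-torsor comes from $M$. On every geometric fiber, the monodromy maps the pro-$\ell$ fundamental group isomorphically onto $\Pi$.
\end{lemma}

\begin{proof}
By \cite[Exp.~XIII, 4.3 and 4.4]{SGA1}, the homotopy sequence of any geometric fiber, with the group of the fiber replaced by its pro-$\ell$ quotient, is split exact. Thus $\Pi\rtimes\pi_1(M)$ is a quotient of $\pi_1(\mathcal V)$. The group $\Pi$ is finitely generated, so its automorphisms that are trivial on the Frattini quotient form a pro-$\ell$ group. Take for $A$ the semidirect product of $\Pi$ by the image of $\pi_1(M)$ in $\mathrm{Aut}(\Pi)$.
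\end{proof}

\section{An auxiliary hypersurface}

\subsection{Derivatives of algebraic functions}
Let $t=(t_1,\ldots,t_r)$ be the coordinates of $\A^r$, let $\Delta\in k[t]$ be non-zero, and put $\Omega:=\{\Delta\neq0\}$. Let $W\to\Omega$ be a connected finite étale cover of degree $\nu$.

Denote by $R_e(W)$ the set of $F\in k(W)$ that satisfy an equation
\begin{equation}\label{eq:integral}
F^m+a_1F^{m-1}+\cdots+a_m=0,\qquad a_j\in k[t],\quad \deg a_j\leq je.
\end{equation}
Equivalently, $|F|\leq\max(1,|t_1|,\ldots,|t_r|)^e$ for every absolute value of $k(W)$ lying over a prime divisor of $\PP^r$. One may then take the characteristic polynomial of $F$ in \eqref{eq:integral}. So $R_e(W)$ is a vector space of regular functions on $W$, and we have $R_eR_{e'}\subset R_{e+e'}$. The trace and the norm of $F\in R_e(W)$ are polynomials of degrees at most $e$ and $\nu e$.

For some $e_0$, the space $R_{e_0}(W)$ contains a basis $(\theta_j)$ of $k(W)$ over $k(t)$. The combinations of the $\theta_j$ with polynomial coefficients bound $\dim R_e(W)$ from below, and the injection $F\mapsto(\mathrm{Tr}\,F\theta_j)_j$ bounds it from above. We get
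\begin{equation}\label{eq:dimension}
\dim R_e(W)\sim \nu\,e^r/r!\qquad(e\to\infty).
\end{equation}

Since $W$ is étale over $\A^r$, there is a unique homomorphism
\[
\cO(W)\to\cO(W)[[y_1,\ldots,y_r]],\qquad F\mapsto\sum_\alpha(\partial_\alpha F)\,y^\alpha,
\]
which lifts the identity and sends $t$ to $t+y$. The values of the Hasse derivatives $\partial_\alpha F$ at a point are the Taylor coefficients of $F$ at that point.

\begin{definition}
The cover $W$ is \emph{$D$-admissible} if it is a finite étale cover, with monodromy group an $\ell$-group, of a connected component $W_0$ of
\[
\{(t,z_1,z_2):\ f_1(t,z_1)=f_2(t,z_2)=0,\ \Delta(t)\neq0\},
\]
where $f_i$ is monic in $z_i$, its discriminant divides $\Delta$, and $f_1,f_2,\Delta$ have total degree at most $D$.
\end{definition}

The point of the next estimate is that it does not involve the degree of $W$ over $W_0$.

\begin{lemma}\label{lem:derivative}
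Let $W$ be $D$-admissible, and put $w:=2D^3$. For every $F\in R_e(W)$ and every $\alpha$,
\[
F_\alpha:=\Delta^{2|\alpha|}\,\partial_\alpha F\ \in\ R_{e+w|\alpha|}(W).
\]
\end{lemma}

\begin{proof}
Fix an absolute value as above. Let $L$ be the completion of $k(W)$, let $O$ be its valuation ring, and let $\varpi$ be a uniformizer. Choose $\lambda\in\{1,t_1,\ldots,t_r\}$ of maximal absolute value, and put
\[
c:=\bigl(\Delta/\lambda^{D^3}\bigr)^2\in O,\qquad S:=O[[y_1,\ldots,y_r]].
\]
We claim that the homomorphism $\tau:\cO(W)\to L[[y]]$ given by $\tau(F)=\sum_\alpha(\partial_\alpha F)(cy)^\alpha$ takes its values in $S[1/\varpi]$.

Let $f$ be one of the $f_i$, let $\delta$ be its degree in the last variable, and let $z=z_i\in L$. The polynomial
\[
P(y,T):=\lambda^{-D\delta}f(t+cy,\lambda^DT)
\]
is monic in $T$, has coefficients in $O$, and is congruent to $P(0,T)$ modulo $c\cdot(y)$. The element $T_0=z/\lambda^D$ is a root of $P(0,T)$. The derivative $b$ at this root satisfies
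\[
|b|\geq|\mathrm{disc}\,P(0,T)|\geq|\Delta|\cdot|\lambda|^{-D-D\delta(\delta-1)}\geq|c|^{1/2}.
\]
Hence $b^{-2}P(y,T_0+bT)$ has coefficients in $O$, and it is congruent to $T$ modulo $(y,T^2)$. By Hensel's lemma it has a root in $(y)S$. Uniqueness of the lift of a simple root in $L[[y]]$ gives $\tau(z)\in S[1/\varpi]$. Moreover $|c\lambda^D|\leq|\Delta|$, so that $\Delta(t+cy)\in\Delta\cdot(1+(y)S)$. Thus $\tau$ defines a morphism
\[
\Spec S[1/\varpi]\to W_0.
\]

Pull back $W$ along this morphism. The inclusion $k(W)\subset L$ gives an $L$-point above $y=0$. If its connected component had degree greater than $1$, it would dominate a connected $\Z/\ell\Z$-torsor, because a proper subgroup of an $\ell$-group lies in a normal subgroup of index $\ell$. Now $S[1/\varpi]$ is factorial, its group of units is $L^\times\times(1+(y)S)$, and the second factor is $\ell$-divisible. By Kummer theory, a $\Z/\ell\Z$-torsor with an $L$-point above $y=0$ is trivial. So the component has degree $1$. It gives a homomorphism $\cO(W)\to S[1/\varpi]$, which equals $\tau$ since $W$ is étale over $\A^r$. This proves the claim.

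By \eqref{eq:integral}, the element $\tau(F)/\lambda^e$ is integral over $S$. It therefore lies in $S$, which means that $|c^{|\alpha|}\partial_\alpha F|\leq|\lambda|^e$ for all $\alpha$.
\end{proof}

\subsection{Curves that meet a subvariety of small degree}

\begin{proposition}\label{prop:aux}
Let $W\to\Omega$ be $D$-admissible of degree $\nu$, let $w=2D^3$, and let $h\geq1$ be an integer. Let $V$ be a connected component of the inverse image in $W$ of
\[
\Lambda:=\{t_{n+1}=\cdots=t_r=0\},
\]
of degree $\nu'$ over $\Lambda\cap\Omega$. Assume that
\[
\nu/\nu'>r!\,(3hw)^r.
\]
Then there is a non-zero $\Phi\in k[t]$, of degree at most $r\nu(w+1)$, that vanishes on every irreducible curve $C\subset W$ with the following two properties: $C$ meets $V$, and $t^*\cO_{\PP^r}(1)$ has degree at most $h$ on the smooth projective model of $C$.
\end{proposition}

\begin{proof}
Let $j$ be a large integer, and put
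\[
m:=rj,\qquad e:=(w+1)m,\qquad T:=2he.
\]
We look for $F\in R_e(W)$ such that $F_\alpha|_V=0$ for all the $\alpha$ with $|\alpha|<T$ that involve only the last $r-n$ variables. There are at most $T^{r-n}$ such $\alpha$. By Lemma \ref{lem:derivative} and \eqref{eq:integral}, each $F_\alpha|_V$ belongs to $R_{e+wT}(V)$. So, by \eqref{eq:dimension}, the number of linear conditions is at most
\[
(\nu'+o(1))\,T^{r-n}(e+wT)^n\leq(\nu'+o(1))\,(3hw)^re^r.
\]
This is smaller than $\dim R_e(W)$ when $j$ is large, and a non-zero solution $F$ exists. It vanishes to order at least $T$ at every point of $V$.

Let $C$ be a curve as in the statement, and let $\alpha$ be any multi-index with $|\alpha|<m$. The restriction of $F_\alpha$ to the smooth projective model of $C$ has at most $h(e+w|\alpha|)$ poles. It vanishes to order at least $T-|\alpha|$ at a point above $V$. Since
\[
T-|\alpha|-h(e+w|\alpha|)=h(w+1)m-(hw+1)|\alpha|>0,
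\]
this restriction is zero. Thus $F$ vanishes to order at least $m$ at every point of $C$.

The norm of $F$ is a non-zero polynomial of degree at most $\nu e=j\cdot r\nu(w+1)$, and it is divisible by $F$ in $\cO(W)$. As $W\to\Omega$ is étale, the norm has multiplicity at least $rj$ at every point of $t(C)$, for every $C$. Lemma \ref{lem:skoda} concludes the proof.
\end{proof}

\section{Families of polynomial degree}

\subsection{The setting}\label{sec:setting}
We fix the following data.
\begin{enumerate}
\item A family of curves $\cC\to M$ which satisfies the hypotheses of Lemma \ref{lem:fibration}, with $M$ affine.
\item A morphism of quasi-projective $k$-schemes $\cX\to\cC$.
\item A pro-$\ell$ torsor on $\cX$. We assume either that it is large on the fiber above every closed point of $\cC$, or that it is large on the geometric generic fiber of $\cX_m\to\cC_m$ for every $m\in M(k)$.
\item An affine open subset $Y\subset\cX$, with a closed embedding $Y\subset\A^N$.
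\end{enumerate}
Let $\Sigma_h$ be the set of curves of degree at most $h$ in $\A^N$ that have the form $s(\cC_m)\cap Y$, where $m\in M(k)$ and $s$ is a section of $\cX_m\to\cC_m$.

A \emph{family} is an irreducible closed subset $Z\subset\A^c\times Y$ such that $Z\to Y\to M$ is given by polynomials in the coordinates of $\A^c$, for some affine embedding of $M$. We write $(u,x)$ for the points of $Z$, and $Z_u\subset Y$ for its fibers.

\begin{proposition}\label{prop:families}
There is a constant $\kappa$ such that, for every $h\geq2$, there are at most $h^\kappa$ families $Z\subset\A^c\times Y$, with $c\leq\kappa$ and $\deg Z\leq h^\kappa$, having the following property. Every $C\in\Sigma_h$ is an irreducible component of a fiber $Z_u$ of one of them.

Moreover, if $k_0\subset k$ is a perfect subfield and $C$ has more than $h^\kappa$ points in $k_0^N$, one can take $u\in k_0^c$.
\end{proposition}

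The proof has three steps. We choose étale coordinates on a family, we find a relation between any two points of a curve in it, and we use this relation to lower the dimension of the fibers. The exponents $O(1)$ below depend only on the fixed data and on $c$.

\subsection{Étale coordinates}

\begin{lemma}\label{lem:coordinates}
Let $Z\subset\A^c\times\A^N$ be irreducible and closed, of degree at most $D$, where $D\geq2$. Let $a$ be the dimension of its generic fiber over its image in $\A^c$. If $p>0$, replace $Z$ by its reduced inverse image under $(u_i)\mapsto(u_i^Q)$, where $Q$ is the largest power of $p$ with $Q\leq D$. Then $\deg Z\leq D^{O(1)}$, and there are coordinates $t=(u_I,x_J)$ with $|J|=a$, a non-zero $\Delta\in k[t]$ and an integer $D_1\leq D^{O(1)}$ with the following properties.
\begin{enumerate}
\item The open set $Z^\circ:=Z\cap\{\Delta\neq0\}$ is isomorphic, over $\{\Delta\neq0\}$, to a hypersurface $f(t,z)=0$. Here $f$ is monic in $z$, its discriminant divides $\Delta$, and $\deg f,\deg\Delta\leq D_1$.
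\item Each $\Delta x_j$ belongs to $R_{D_1}(Z^\circ)$.
\item Let $W_0$ be the connected component of $Z^\circ\times_{\A^I}Z^\circ$ that contains the diagonal. The two projections $W_0\to\A^c$ coincide. In particular, $u$ is constant on each connected component of a fiber of $Z^\circ\to\A^I$.
\end{enumerate}
\end{lemma}

\begin{proof}
We start with the original $Z$. Let $K_0\subset k(Z)$ be the field generated by the $u_i$. A finite set of generators of an extension of a perfect field contains a separating transcendence basis. Choose such a basis $u_I$ for $K_0/k$, and such a basis $x_J$ for $K_0^{\mathrm{perf}}k(Z)/K_0^{\mathrm{perf}}$.

Suppose that $p>0$, and let $L$ be the separable closure of $k(u_I,x_J)$. Each $x_j$ has degree at most $D$ over $k(u_I,x_J)$, so it lies in $L^{1/Q}$. It also lies in $L(u_I^{1/p^\infty})$. Since $(u_I,x_J)$ is a $p$-basis of $L$, these two fields intersect in $L(u_I^{1/Q})$. Also $K_0^{1/Q}$ is separable over $k(u_I^{1/Q})$. So, after the replacement, $k(Z)$ is separable over $k(t)$, and each $u_i$ is separable over $k(u_I)$. The degree of $Z$ is now at most $D_0:=D^{c+1}$. These assertions also hold when $p=0$.

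Every linear form $\xi$ satisfies on $Z$ an irreducible equation over $k[t]$ of total degree at most $D_0$. If $a_\xi\in k[t]$ is its leading coefficient, then $a_\xi\xi$ satisfies \eqref{eq:integral} with $e=D_0$. Take $z=a_\xi\xi$ for a linear form $\xi$ that generates $k(Z)$ over $k(t)$, and let $f$ be the minimal polynomial of $z$. Let $\Delta$ be the product of $\mathrm{disc}\,f$ and of the $a_\xi$ for all the coordinates $\xi$. Then $Z^\circ$ is finite and birational over the smooth variety $\{f=0,\ \Delta\neq0\}$, hence isomorphic to it. This proves (1) and (2).

For (3), let $P(u_I,u_i)=0$ be the irreducible equation of $u_i$. On the integral variety $W_0$, we have
\[
0=P(u_I,u_i)-P(u_I,u_i')=(u_i-u_i')P_1,
\]
and $P_1$ restricts on the diagonal to $\partial P/\partial u_i\neq0$. Hence $u_i=u_i'$.
\end{proof}

The replacement in Lemma \ref{lem:coordinates} turns a family into a family with the same fibers. Their parameters are replaced by $Q$-th roots.

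\subsection{A relation between two points of a section}

\begin{lemma}\label{lem:relation}
Let $Z$ be a family of degree at most $D$, where $D\geq h$. Apply Lemma \ref{lem:coordinates} to it, and assume that $a\geq2$. There is a non-zero polynomial $\Phi$ of degree at most $D^{O(1)}$ such that
\[
\Phi(u_I,x_J,x_J')=0
\]
whenever $C\in\Sigma_h$, $C\subset Z_u$, and $x,x'\in C$ are such that $(u,x),(u,x')\in Z^\circ$.
\end{lemma}

\begin{proof}
For such a pair $(u,C)$, write $C^\circ:=(\{u\}\times C)\cap Z^\circ$. We may assume that there is at least one pair with $C^\circ\neq\emptyset$.

Let $\Pi\subset A$ be given by Lemma \ref{lem:fibration} for $\cC\to M$, and let $d$ be the number of generators of $\Pi$. The product of the given torsor with the pullback of the $A$-torsor is a torsor on $\cX$ under a pro-$\ell$ group $G$, equipped with a projection $G\to A$. Choose a base point of $Z^\circ$, and take its diagonal image as a base point of $W_0$. Let
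\[
E\subset G,\qquad E_2\subset E\times E
\]
be the monodromy groups of $Z^\circ$ and of $W_0$. The group $E_2$ contains the diagonal of $E$. Therefore
\[
E_2=\{(\gamma,\gamma\eta):\ \gamma\in E,\ \eta\in E_0\}
\]
for a closed normal subgroup $E_0$ of $E$. By Lemma \ref{lem:coordinates}(3), the two maps $W_0\to M$ coincide, so the image of $E_0$ in $A$ lies in $\Pi$. The kernel $\Gamma$ of $E_0\to\Pi$ is normal in $E$.

Let $(u,C)$ be a pair as above, coming from a section over $\cC_m$, and let $P\in C^\circ$. Choose an étale path in $Z^\circ$ from the base point to $P$. The curve $\{P\}\times C^\circ$ is connected and meets the diagonal, so it lies in $W_0$. Its monodromy group, transported along the diagonal path, has the form $1\times H_C$ with $H_C\subset E_0$. The section is defined on all of $\cC_m$, so $H_C$ is a quotient of the pro-$\ell$ fundamental group of $\cC_m$. That group maps isomorphically onto $\Pi$. It follows that $E_0/\Gamma\simeq\Pi$, and that $H_C$ is a complement of $\Gamma$ in $E_0$.

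We check that $\Gamma$ is infinite. Let $F$ be the connected component through $P$ of the fiber of $Z^\circ\to\A^I$. It is a subvariety of $\cX_m$ of dimension $a\geq2$ that dominates $\cC_m$, and $\{P\}\times F\subset W_0$. So $F$ contains a curve lying in a geometric fiber of $\cX\to\cC$ on which the torsor is large. The monodromy of the normalization of this curve is infinite, and its image in $A$ is trivial. It is thus an infinite subgroup of $\Gamma$.

Put
\[
n:=|I|+a,\qquad r:=n+a,\qquad w:=2(2D_1)^3,
\]
and let $\mu$ be the smallest power of $\ell$ that exceeds $r!(3hw)^r$. Lemma \ref{lem:group}, applied to $\Gamma\subset E_0\subset E$, gives a set $\mathcal H$. For $H\in\mathcal H$, the normalizer $E_H$ of $H$ in $E$ has index $m_H\leq\mu^d$. The subgroup
\[
\{(\gamma,\gamma\eta):\ \gamma\in E_H,\ \eta\in H\}\subset E_2
\]
defines a pointed connected étale cover $W_H\to W_0$ of degree $m_H\mu$. Let $V_H$ be the component of the inverse image of the diagonal that contains the base point. It corresponds to $E_H$, so its degree over $Z^\circ$ is only $m_H$. If $H_C\subset H$, the curve $\{P\}\times C^\circ$ lifts isomorphically to a curve in $W_H$ that meets $V_H$.

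Use the coordinates $(u_I,x_J,x_J'-x_J)$ on $\A^r$, and the polynomial $\Delta(u_I,x_J)\Delta(u_I,x_J')$. The cover $W_H$ is $2D_1$-admissible, and $V_H$ is a component of the inverse image of $\{x_J'=x_J\}$. The degree of $W_0$ over $\A^r$ is at most $D_1^2$, and it is at least the degree of $Z^\circ$ over $\A^n$. In the notation of Proposition \ref{prop:aux}, we thus have
\[
\nu/\nu'\geq\mu,\qquad \nu\leq\mu^{d+1}D_1^2.
\]
That proposition gives a polynomial $\Phi_H$ of degree $D^{O(1)}$ that vanishes on all the lifted curves. The product of the $\Phi_H$, for $H\in\mathcal H$, has the required properties.
\end{proof}

\subsection{Lowering the dimension of the fibers}

\begin{proof}[Proof of Proposition \ref{prop:families}]
We may assume that $h$ is an integer. Say that a closed set $Z\subset\A^c\times Y$ \emph{carries $C$ in dimension $b$ at $u$} if $C\subset Z_u$ and all the components of $Z_u$ that contain $C$ have dimension at most $b$. This property passes to any closed subset of $Z$ that contains $\{u\}\times C$. For $b=1$, it says that $C$ is a component of $Z_u$.

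Embed $M$ in an affine space. The irreducible components of the graph of $Y\to M$ are families. Together they carry all the curves of $\Sigma_h$ in dimension $N$. The coordinates of $M$ are given on $Y$ by polynomials in $x$, which need not have coefficients in $k_0$; we return to this point at the end.

Let $Z$ be a family of degree at most $D$, where $D\geq h$, that carries some curves in dimension $b\geq2$. Apply Lemma \ref{lem:coordinates}. Semicontinuity of the dimension of fibers gives $a\leq b$. If $a\leq1$, put $\varphi:=1$ and $Z^+:=Z$. If $a\geq2$, take $\Phi$ from Lemma \ref{lem:relation}, let $\varphi(u_I,x_J)$ be a non-zero coefficient of $\Phi$ as a polynomial in $x_J'$, and put
\[
Z^+:=\{(u,v,x)\in\A^{c+a}\times Y:\ (u,x)\in Z,\ \Phi(u_I,v,x_J)=0\}.
\]
In both cases, put $Z^-:=Z\cap\{\Delta\varphi=0\}$. This is a proper closed subset of $Z$. The sets $Z^\pm$ have degree $D^{O(1)}$, and their irreducible components are families.

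Suppose that $Z$ carries $C$ in dimension $b$ at $u$. If $\Delta\varphi$ vanishes on $\{u\}\times C$, then $Z^-$ carries $C$ in dimension $b$. Otherwise, choose $x^0\in C$ such that $\Delta\varphi$ does not vanish at $(u,x^0)$. This excludes at most $h\deg(\Delta\varphi)$ points. If $a\leq1$, then $Z^+$ carries $C$ in dimension $1$. If $a\geq2$, the polynomial $\Phi(u_I,x^0_J,\cdot)$ is non-zero and vanishes on $C$. The map $x_J$ is quasi-finite on $Z_u$ near $x^0$. So $Z^+$ carries $C$ in dimension $a-1\leq b-1$ at $(u,x^0_J)$.

Replace $Z$ by the components of $Z^\pm$ and repeat, until $b=1$. The pair $(b,\dim Z)$ decreases lexicographically. The integer $c$ increases only when $b$ decreases, and by at most $N$. Both $c$ and the number of rounds are therefore bounded independently of $h$. This proves the first assertion.

The construction changes a parameter only by taking $Q$-th roots and by appending coordinates of a point $x^0\in C$, which has to avoid $h^{O(1)}$ points. This proves the second assertion, provided that the initial parameter lies in $k_0$. To arrange this independently of $k_0$, start instead from the components of
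\[
Y\times_MY\subset\A^N\times Y.
\]
They are families too, and they carry each $C\in\Sigma_h$ in dimension $N$ at any parameter $u\in C$.
\end{proof}

\section{Counting points over finite fields}

We first deduce a bound for integral points.

\begin{corollary}\label{cor:integral}
Let $U$ be a smooth geometrically connected curve over $\F_q$, and let $\cX\to U$ be a morphism from a quasi-projective $\F_q$-scheme, embedded in a projective space. Assume that $\cX_{\overline\F_q}$ carries a pro-$\ell$ torsor that is large on the geometric generic fiber. Then the sections $U\to\cX$ of degree at most $h$ number $h^{O(1)}$.
\end{corollary}

\begin{proof}
Cover $\cX$ by finitely many affine open sets $Y\subset\A^N_{\F_q}$. A section of degree at most $h$ that meets $Y$ gives a closed curve $C\subset Y$ of degree $O(h)$. This curve is the complement of $O(h)$ geometric points in the smooth completion of $U$.

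Apply Proposition \ref{prop:families} over $\overline\F_q$, with $M$ a point. By the Weil bounds, there is an extension $k_0$ of $\F_q$ with $h^{O(1)}$ elements over which all these curves have enough points for the second assertion to apply. So each $C$ is a component of a fiber $Z_u$ with $u\in k_0^c$. There are $h^{O(1)}$ pairs $(Z,u)$, and each $Z_u$ has at most $\deg Z$ components.
\end{proof}

In this corollary, it is not enough to assume that the generic fiber is $\ell$-large. Indeed, the affine line in characteristic $p$ has Artin--Schreier covers of positive genus, and it has $q^{h+1}$ points over $\F_q[t]$ of degree at most $h$. For proper varieties, the following lemma removes the difficulty.

\begin{lemma}\label{lem:chevalley}
In either case of Theorem \ref{thm:points}, assume that $X(K)\neq\emptyset$. There are a finite cover $B'\to B$, a dense open set $U\subset B'$, a smooth projective morphism $\cX\to U$ and a $B$-morphism $\cX\to\overline{\cX}$ with the following properties. Over $\overline k$, each connected component of $\cX$ carries a pro-$\ell$ torsor that is large on the geometric generic fiber. Every point of $X(K)$ of height at most $h$ lifts to a section $U\to\cX$ of degree $O(h)$.
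\end{lemma}

\begin{proof}
Choose a connected finite étale cover $X'\to X_{\overline K}$ whose universal pro-$\ell$ torsor is large. It is defined over a finite separable extension $K_1$ of $K$. Since $X$ is proper, the fibers of $X'$ above the points of $X(K)$ are unramified outside a fixed finite set of places of $K_1$.

These fibers have only finitely many splitting fields. In characteristic $0$, this holds because the fundamental group of a curve over $k$ is finitely generated. If $k$ is finite, then for each place $v$ the space $X(K_{1,v})$ is compact, and the isomorphism class of the fiber is locally constant on it. The discriminants are thus bounded, and Hermite's theorem for function fields applies \cite[Theorem 8.23.5]{Goss}.

So all the points of $X(K)$ lift to $X'(K')$, for a single finite separable extension $K'$ of $K_1$. Enlarge $K'$ so that its Galois group acts trivially on $H^1(X'_{\overline K},\Z/\ell\Z)$, and let $B'$ be its smooth projective curve. Spread out $X'$ and its morphism to $X$ over an open set $U\subset B'$. The resulting $\cX\to U$ has a section, and Lemma \ref{lem:fibration} provides the torsor. The bound on the degrees holds because the pullback to $X'$ of an ample line bundle on $X$ is ample.
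\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:points}(2)]
Apply Corollary \ref{cor:integral} to the morphism $\cX\to U$ of Lemma \ref{lem:chevalley}, over the constant field of $K'$. Distinct points of $X(K)$ have distinct lifts.
\end{proof}

\section{Counting irreducible components}

The field $k$ is again algebraically closed. The general fiber of a family given by Proposition \ref{prop:families} need not contain a section, so we still have to control the parameters at which sections appear.

Let $M_0$ be an affine variety, and let $\overline{\cC}\to M_0$ be a smooth projective family of connected curves. Let $\overline{\cX}\to\overline{\cC}$ be a morphism over $M_0$, with $\overline{\cX}$ closed in $\PP^n\times M_0$. Denote by $\Sec$ the $M_0$-scheme of sections of the morphisms $\overline{\cX}_m\to\overline{\cC}_m$. The degree of the image in $\PP^n$ is locally constant on $\Sec$.

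\begin{lemma}\label{lem:components}
Let $Y\subset\A^N$ be closed, and let $\psi:Y\to\overline{\cX}\cap(\A^n\times M_0)$ be a morphism whose first component is a coordinate projection. Let $Z\subset\A^c\times Y$ be irreducible and closed, of degree at most $D$, where $D\geq2$. Assume that $Z\to M_0$ is given by polynomials in $u$. Consider the sections whose image is the closure of $\psi(C)$, for a one-dimensional component $C$ of a fiber $Z_u$. They lie in a union of $D^{O(1)}$ irreducible closed subsets of $\Sec$, where the exponent depends only on $c$ and $N$.
\end{lemma}

We postpone the proof, and first deduce the two remaining statements of the introduction.

\begin{proof}[Proof of Theorem \ref{thm:points}(1)]
Take $\cX\to U$ from Lemma \ref{lem:chevalley}, and let $M$ and $M_0$ be points. Cover $\cX$ by finitely many affine open sets $Y$, each of which maps into a standard chart of the projective space containing $\overline{\cX}$. Include the coordinates of this chart among those of $Y$.

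Every section of $\overline{\cX}\to B$ of degree at most $h$ is then the closure of the image of a curve in $\Sigma_{O(h)}$, for one of the sets $Y$. By Proposition \ref{prop:families} and Lemma \ref{lem:components}, these sections lie in $h^{O(1)}$ irreducible closed subsets of $\Sec$. The degree is constant on each subset. So the part of $\Sec$ of degree at most $h$ is a union of $h^{O(1)}$ irreducible sets.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:curves}]
All the curves of genus $g$ occur in finitely many smooth projective families $\overline{\cC}\to M_0$ with affine base. Fix one of them, and put $\overline{\cX}:=X\times\overline{\cC}$. A morphism $f:\overline{\cC}_m\to X$ is the same as a section, whose degree is an increasing affine function of $\deg f$ for a product embedding. It suffices to cover the sections of degree $O(h)$ by $h^{O(1)}$ irreducible subsets of $\Sec$.

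Let $X'\to X$ be a finite étale cover with a large pro-$\ell$ torsor. A connected component of $\overline{\cC}_m\times_XX'$ is an étale cover of $\overline{\cC}_m$ of bounded degree, and it maps to $X'$ with degree $O(h)$. The étale covers of bounded degree of the fibers of $\overline{\cC}$ form a bounded family. They therefore occur in finitely many smooth projective families $\cC\to M$, equipped with compatible morphisms to $\overline{\cC}\to M_0$. After stratifying the bases and passing to étale covers of the strata, we may assume that these families satisfy condition (1) of \S\ref{sec:setting}.

On $\cX:=X'\times\cC$, the pullback of the torsor is large above every closed point of $\cC$. We conclude as in the previous proof, using Proposition \ref{prop:families} for $\cX$ and Lemma \ref{lem:components} for the morphism $\cX\to\overline{\cX}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:components}]
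We argue by induction on $\dim Z$. We may thus discard the curves $\{u\}\times C$ that lie in a given hypersurface of degree $D^{O(1)}$ not containing $Z$. Apply Lemma \ref{lem:coordinates}, enlarge $D$ so that it still bounds $\deg Z$, and discard the curves on which $\Delta$ vanishes. If any curve remains, then $a=1$.

For a geometric point $P$ of $Z^\circ$, let $C_P$ be the connected component through $P$ of the fiber of the smooth morphism $Z^\circ\to\A^I$. It is a curve of degree at most $D$. Let $\delta(P)\leq D$ be the degree of the closure of its image in $\A^n$, with $\delta(P)=0$ if the image is a point.

We claim that $\delta(P)$ takes its generic value outside a hypersurface of degree $D^{O(1)}$. Put $j:=2D^2$. Let $\rho(P)$ be the dimension of the space of restrictions to $C_P$ of the polynomials on $\A^n$ of degree at most $j$. We have
\[
j\delta(P)-D^2\leq\rho(P)\leq j\delta(P)+1.
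\]
The upper bound is read on the normalization of the image curve, and the lower bound on a birational plane projection. So $\rho(P)$ determines $\delta(P)$.

A polynomial of degree at most $j$ vanishes on $C_P$ if and only if it vanishes there to order greater than $jD$ at $P$. Hence $\rho(P)$ is the rank at $P$ of the matrix
\[
\bigl(\Delta^{2i}\,\partial_i(\Delta^jx^\beta)\bigr)_{0\leq i\leq jD,\ |\beta|\leq j},
\]
where $x^\beta$ runs over monomials on $\A^n$, and $\partial_i$ is the Hasse derivative in the single variable $x_J$. This matrix has size $D^{O(1)}$. By Lemmas \ref{lem:derivative} and \ref{lem:coordinates}, its entries lie in $R_e(Z^\circ)$ with $e\leq D^{O(1)}$. The norm of a non-zero minor of maximal size is a polynomial of degree $D^{O(1)}$. This proves the claim, and we discard the curves on which this norm vanishes.

Each remaining section $s$ is the closure of $\psi(C_P)$, for a closed point $P$ at which $\delta$ has its generic value. Choose a discrete valuation ring $R$ of $k(Z)$ centered at $P$. The smooth $R$-curve $Z^\circ\times_{\A^I}\Spec R$ has a tautological section. The connected component that contains it is irreducible, has a geometrically integral generic fiber, and contains $C_P$ in its special fiber. By Lemma \ref{lem:coordinates}(3), it maps to $\overline{\cX}\times_{M_0}\Spec R$. Let $\mathcal S$ be the closure of its image.

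The scheme $\mathcal S$ is integral and flat over $R$, with fibers of degree $\delta(P)$. Its special fiber contains the image of $s$, which already has degree $\delta(P)$. So this fiber is irreducible and generically reduced. It follows that $\mathcal S\to\overline{\cC}\times_{M_0}\Spec R$ is finite of degree $1$. It is an isomorphism, because the target is normal.

We have obtained an $R$-point of $\Sec$ that specializes to $s$. Its generic point is defined by the curve through the generic point of $Z^\circ$, and does not depend on $P$. All the remaining sections therefore lie in the closure of a single point of $\Sec$.
\end{proof}

\end{document}
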